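\documentclass[12pt,reqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill $\square$ \vspace{0.2cm}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{hyp}[lemma]{Hypothesis}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{nota}[lemma]{Notation}

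\title{Diffusive behaviour of the anharmonic rotor chain with conservative noise:
convergence to the nonlinear heat equation and Fourier's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a chain of $N$ rotors, coupled through an arbitrary smooth periodic
potential, whose ends are in contact with Langevin heat baths. The Hamiltonian
dynamics is perturbed by a noise that conserves energy and acts on the velocities
only. The potential, the strength of the noise and the two temperatures are fixed,
and none of them is assumed to be small or large.

\medskip

We show that, in the diffusive scaling, the energy profile converges to the solution
of a nonlinear heat equation. The conductivity $\kappa$ is given by the Green-Kubo
formula. We also establish Fourier's law far from equilibrium: the stationary current
satisfies $NJ_N\to\int_{T_+}^{T_-}\kappa(T)\,dT$. To our knowledge, such results were
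available for harmonic chains only.

\medskip

The noise leaves all functions of the positions undamped, so that the usual
non-gradient method does not apply. We use instead that every singular term contains
a damped factor, together with a sublinearity estimate for correctors and a position
operator whose commutator with the Liouville operator is bounded.
\end{abstract}

\tableofcontents

\section{Introduction}

Deriving Fourier's law from the dynamics of a chain of anharmonic oscillators is a
classical open problem \cite{BLR00}. A much studied version of it keeps the
Hamiltonian dynamics and adds a noise which conserves energy and acts on the
velocities. Two questions are then asked. Does the energy profile obey a heat
equation on the diffusive time scale? Between two heat baths, is the stationary
current asymptotic to a constant over the length of the chain, the constant being
given by the Green-Kubo formula?

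\medskip

For harmonic chains the theory is well developed. Bernardin and Olla \cite{BO05}
proved Fourier's law for the noise used in the present paper. The time-dependent
problem is studied, for this noise or for velocity flips, in \cite{Ber07},
\cite{Sim13} and \cite{KOS18}. These works rest on an exact decomposition of the
current into a gradient and a time derivative, which is lost when the forces are
nonlinear.

For anharmonic chains less is known. The regular stationary states of the infinite
system are classified in \cite{FFL94}, and the Euler scale is treated in
\cite{BEO14}. Convergence of the Green-Kubo formula is proved for various noises in
\cite{BLLO09} and \cite{BO11}, without relating it to the current of the boundary
driven chain. Liverani and Olla \cite{LO12} take a weak coupling limit at fixed $N$.
Letizia and Olla \cite{LO17} obtain a diffusive limit when every particle is
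thermostatted, so that energy is not conserved. The closest result is due to Olla and
Sasada \cite{OS13}. They derive the linearized heat equation for fluctuations
\emph{in equilibrium}, with a noise that also moves the \emph{positions}, and for
potentials \emph{close to harmonic}. As far as we know, neither of the two questions
above has been answered for any anharmonic chain.

The obstacle is that Varadhan's non-gradient method \cite{Var93} requires the noise
to have a spectral gap on the energy shells and to dominate the Liouville operator.
A noise acting on velocities does neither.

\medskip

A similar obstacle is overcome by Castella and Dumas \cite{CD10} for the
Maxwell-Bloch system. There, relaxation acts on the coherences and not on the
populations. This \emph{partial} relaxation is enough, because each singular term of
the energy estimate contains a coherence. The limit equations are then selected by a
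sublinearity condition on the correctors, expressed through averaging operators
\cite{Lan98}.

We carry this idea over to the chain. Functions that are odd in the velocities play
the part of the coherences, and the Liouville operator always pairs an even function
with an odd one. This allows us to answer both questions for the rotor chain, with
any smooth periodic potential. The boundedness of the potential is used in several
places: Fermi-Pasta-Ulam chains are not covered, nor is the noise consisting of
velocity flips alone.

Several other ideas are borrowed. The one-block and two-block estimates come from
\cite{GPV88}, and our uniqueness theorem for correctors takes the place of
Varadhan's theorem on closed forms. Parity is used for the Green-Kubo formula in
\cite{BLLO09} and \cite{BO11}. The test function of Section~\ref{SecPos} is the one
of $L^2$ hypocoercivity \cite{DMS15}, and stability in $H^{-1}$ goes back to
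\cite{CY92}. The position operator of Section~\ref{SecLoc} is related to the fact
that Lipschitz flows propagate a logarithm of a derivative (see \cite{Leg18}); we do
not know of an earlier use on a lattice.

\section{Presentation of the results}

\subsection{The model}

Particle $x\in\{1,\dots,N\}$ has an angle $q_x\in\T=\R/2\pi\Z$ and a velocity
$p_x\in\R$. The state of the chain consists of the $p_x$ and of the differences
$r_x=q_{x+1}-q_x$, $1\le x<N$. The potential $V\geq0$ is any function in
$C^\infty(\T)$, for instance $V=1-\cos r$. Omitting throughout the terms that involve
$r_0$ or $r_N$, we set
\[
D_x=\partial_{q_x}=\partial_{r_{x-1}}-\partial_{r_x},\qquad
F_x=V'(r_x)-V'(r_{x-1}),\qquad e_x=\tfrac12p_x^2+V(r_x).
\]
The generator of the dynamics is
\begin{equation}\label{gen}
L_N=A+\gamma S+\tilde\gamma\,(B_-+B_+),
\end{equation}
where $\gamma,\tilde\gamma>0$ and
\begin{align*}
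&A=\sum_x\big(p_xD_x+F_x\partial_{p_x}\big),\qquad
S=\sum_{x=1}^{N-1}X_x^2,\qquad X_x=p_{x+1}\partial_{p_x}-p_x\partial_{p_{x+1}},\\
&B_-=T_-\partial_{p_1}^2-p_1\partial_{p_1},\qquad
B_+=T_+\partial_{p_N}^2-p_N\partial_{p_N}.
\end{align*}
Here $A$ is the Liouville operator, $S$ exchanges kinetic energy between neighbours,
and $B_\pm$ are heat baths at temperatures $T_\pm>0$.

The energy current through the bond $(x,x+1)$ is $j_x-\gamma(p_{x+1}^2-p_x^2)$, where
$j_x=-p_{x+1}V'(r_x)$. Both parts lie in the range of $X_x$:
\begin{equation}\label{cur}
j_x=X_xa_x\quad\text{with } a_x=-p_xV'(r_x),\qquad p_{x+1}^2-p_x^2=X_x(p_xp_{x+1}).
\end{equation}
We write $\mu_T$ for the product measure proportional to $\prod_x\exp(-e_x/T)$, on
any lattice, and $\en(T)=T/2+\mu_T(V)$. This function is smooth, and $\en'\ge1/2$.

\subsection{The scaling}

Space is divided by $N$ and time is multiplied by $N^2$. We denote by $\nu^N_t$ the
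law of the chain at time $N^2t$, and we observe the energy profile
\[
\pi^N=\frac1N\sum_{x=1}^Ne_x\,\delta_{x/N},\qquad\text{of total mass }\hh=\pi^N(1).
\]
For a test function $G$, the time derivative of $\pi^N(G)$ contains the term
$\sum_xG'(x/N)j_x$, which is a priori of size $N$. The problem is to find its limit.

\subsection{Description of the results}

\paragraph{Main result: the heat equation.}
Consider the chain without baths on the ring $\Z/N\Z$, with $N$ independent variables
$r_x$. Let $L=A+\gamma S$ be its generator and $J=\sum_xj_x$. The Green-Kubo
conductivity is
\begin{equation}\label{GK}
\kappa(T)=\gamma+\lim_{\lambda\downarrow0,\ N\to\infty}\
\frac1{NT^2}\,\big\la J,(\lambda-L)^{-1}J\big\ra_{L^2(\mu_T)}.
\end{equation}
{\bf Theorem~\ref{ThGK}} shows that this limit exists and is a continuous function of
$T$. Set $\Phi(T)=\int_0^T\kappa$. {\bf Theorem~\ref{ThHeat}} states that $\pi^N$
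converges in probability to $\en(\bar T(t,u))\,du$, where
\begin{equation}\label{heat}
\partial_t\,\en(\bar T)=\partial_u\big(\kappa(\bar T)\,\partial_u\bar T\big)
=\partial_u^2\Phi(\bar T),\qquad \bar T(t,0)=T_-,\quad \bar T(t,1)=T_+.
\end{equation}
The only assumption on the initial law, apart from convergence of its profile, is
that its entropy is $O(N)$. Unless $V$ is constant, we have $\kappa>\gamma$ and
$\kappa(T)\to\gamma$ as $T\to\infty$. So the Hamiltonian part contributes to
conduction, and $\kappa$ is not constant.

\paragraph{Describing the asymptotic dynamics (1) - the corrector.}
Near a macroscopic point, the law of the chain is expected to be $(1+v/N)\mu_T$,
where $v$ is a formal extensive sum with $L^*v=0$. The gradient $\zeta=-X_0v$ is a
genuine element of $L^2(\mu_T)$, and we call it a corrector. The central result,
Theorem~\ref{ThUniq}, is that a corrector is determined by the temperature gradient
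it carries.

\paragraph{Describing the asymptotic dynamics (2) - partial relaxation.}
Suppose that this gradient vanishes. On a box of length $n$, the noise bounds the odd
part of $v$ by $O(n^{1/2})$. The even part is much larger, but averaging shows that
it is $o(n^{3/2})$. We localize the equation $L^*v=0$ with a cut-off whose commutator
with $A$ has norm $O(1/n)$. Since $A$ exchanges the two parities, the resulting error
is
\[
O(1/n)\cdot o(n^{3/2})\cdot O(n^{1/2})=o(n).
\]
It has to balance a dissipation of order $n\|\zeta\|^2$, whence $\zeta=0$.

\paragraph{The stationary case.}
{\bf Theorem~\ref{ThFourier}} states that the stationary current $J_N$ and the
stationary profile satisfy
\begin{equation}\label{fourier}
\lim_{N\to\infty}NJ_N=\int_{T_+}^{T_-}\kappa(T)\,dT,\qquad
\Phi(\bar T(u))=(1-u)\Phi(T_-)+u\,\Phi(T_+).
\end{equation}

\subsection{Outline of the paper}

Section~\ref{SecAnsatz} defines correctors. Section~\ref{SecCorr} proves that they
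form a one-dimensional space, and identifies the conductivity. Section~\ref{SecCV}
proves convergence to \eqref{heat}, and Section~\ref{SecStat} treats the stationary
state. Constants $C,c>0$ may depend on the model and on the temperatures, but never
on the lengths $N$, $m$, $n$.

\section{Formulating the Ansatz}\label{SecAnsatz}

In this section and the next one, the lattice is $\Z$ and $L=A+\gamma S$. We fix
$T>0$ and work in $L^2(\mu)$, $\mu=\mu_T$, where $A$ and the $X_y$ are antisymmetric.
The shifts are denoted by $\tau_y$, so that $\tau_yp_0=p_y$.

Let $\cC$ be the space of smooth functions of finitely many variables, all of whose
derivatives grow at most polynomially. Let $\cC_0\subset\cC$ be the set of those that
are compactly supported in their variables. Let $\cP\subset\cC$ be the space of
polynomials in $p$ with coefficients smooth in $r$, and $\cP_n$ the subspace of those
depending only on $(p_x,r_x)_{|x|\le n}$.

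\begin{defn}\label{DefCorr}
A function $\zeta\in L^2(\mu)$, with translates $\zeta_y=\tau_y\zeta$, is a
\emph{corrector} at temperature $T$ if, for all $f\in\cC$ and all finite families
$(b_y)$ in $\cC$,
\begin{equation}\label{corr}
Lf=\sum_yX_yb_y\quad\Longrightarrow\quad\sum_y\la\zeta_y,b_y\ra=0.
\end{equation}
\end{defn}

A corrector defines a shift-invariant linear form on the space $\cR$ of all functions
$Lf+\sum X_yb_y$, by
\[
\xi\Big(Lf+\sum_yX_yb_y\Big)=\sum_y\la\zeta_y,b_y\ra.
\]
In particular $\xi(Af)=-\gamma\sum_y\la\zeta_y,X_yf\ra$. In view of \eqref{cur}, we
call $\xi(p_1^2-p_0^2)=\la\zeta,p_0p_1\ra$ the \emph{slope} of $\zeta$, and
$\xi(j_0)=\la\zeta,a_0\ra$ its \emph{current}.

\begin{nota}\label{NotBox}
For $m\ge n+2$, we set $\Lambda=\{|x|\le n+1\}$, $R=\{|x|\le m\}$, $d=2m+1$, and
\[
K=\frac12\sum_{x\in R}p_x^2,\qquad U=\sum_{x=-n-2}^{n+1}V(r_x),\qquad H=K+U.
\]
The \emph{bonds of $R$} are the indices $-m\le y<m$.
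\end{nota}

Thus $U$ collects the interactions that involve the angles in $\Lambda$, and
\begin{equation}\label{AH}
AH=\sum_{y\in R\setminus\Lambda}p_y\tilde F_y,\qquad\tilde F_y=F_y+D_yU,\qquad
|\tilde F_y|\le C.
\end{equation}
Moreover $X_yH=0$, except that $X_yH=\pm p_yp_{y+1}$ for $y=m$ and $y=-m-1$.

\begin{lemma}\label{LemCut}
(i) Let $f\in\cC$ depend on the sites $|x|\le n$ only, and let $\chi$ be smooth with
$\chi'$ compactly supported. Then
\[
L(\chi(H)f)=\chi(H)Lf+\sum_{|y|\le m+1}X_y\big(f\chi'(H)c_y\big).
\]
Each $c_y$ is a smooth function of $r$, bounded by $C$, times one of $p_y$, $p_{y+1}$,
$p_yp_{y+1}$, and it does not depend on $(p_x)_{|x|\le n}$.

\noindent
(ii) It is enough to check \eqref{corr} for $f\in\cC_0$ and for $b_y$ of at most
linear growth.
\end{lemma}

\pf
No $X_y$ acts on both $f$ and $H$, so the difference is $fL\chi(H)$. Its noise part
is $\gamma\sum_yX_y(f\chi'(H)X_yH)$. For the other part use \eqref{AH}, and write
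$p_y=X_{y-1}p_{y-1}$ if $y\ge n+2$, and $p_y=-X_yp_{y+1}$ if $y\le-n-2$. These vector
fields annihilate $f$ and $H$. This proves (i).

For (ii), take $n$ large, $m=n+2$, and $\chi(H)=\chi_0(\ep H)$ with $\chi_0$ compactly
supported and equal to $1$ near $0$. By (i), a relation $Lf=\sum X_yb_y$ yields a
relation for $\chi(H)f\in\cC_0$. Its coefficients have at most linear growth, and
they converge to the $b_y$ in $L^2(\mu)$ as $\ep\to0$.
\fin

\section{The corrector equation}\label{SecCorr}

\subsection{Damped modes and algebraic projectors}\label{SecAlg}

Let $\Pi$ be the average over all rotations of $(p_x)_{x\in R}$, and let $S_R$ be the
sum of the $X_y^2$ over the bonds of $R$.

\paragraph{$\bullet$ The range of the noise.}
The $X_y$ generate the rotations, so $S_R$ is invertible on the polynomials of bounded
degree with zero spherical mean. Let $\phi\in\cC$ be a polynomial in $(p_x)_{x\in R}$
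whose coefficients are in $\cC$ and rotation invariant. Treating each monomial
separately, we obtain
\begin{equation}\label{range}
\Pi\phi=0\quad\Longrightarrow\quad\phi=S_Rh\in\cR,\quad\text{with }h\in\cC,\ \Pi h=0.
\end{equation}

\paragraph{$\bullet$ The coherences.}
Decompose a function according to its parity in each $p_x$, $x\in R$. Let $P$ be the
projector on the components whose parities are not all equal. If the parities at $y$
and $y+1$ differ, then $e^{\pi X_y}=-1$, and so $|X_y|\ge1$. Hence, summing over the
bonds of $R$,
\begin{equation}\label{gap}
\|Ph\|^2\le\sum_y\|X_yh\|^2 .
\end{equation}

\paragraph{$\bullet$ Moving a velocity.}
Let $\rho^s_{xy}$ be the rotation of angle $s$ in the plane $(p_x,p_y)$. The spectral
gap of Kac's walk \cite{Jan01} implies
\begin{equation}\label{kac}
\|h-\Pi h\|^2\le Cd\,\sup\big\{\|h\circ\rho_{xy}^s-h\|^2:\ x<y\text{ in }R,\ |s|\le\pi\big\}.
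\end{equation}
Let $\rho_y$ be the quarter turn $(p_y,p_{y+1})\mapsto(-p_{y+1},p_y)$, so that
$h\circ\rho_y=e^{-\pi X_y/2}h$. The map $\rho_{x,k}=\rho_{x+k-1}\cdots\rho_x$ carries
$p_x$ to the site $x+k$. With $k=y-x-1$ we have
$\rho^s_{xy}=\rho_{x,k}^{-1}\,\rho^s_{y-1,y}\,\rho_{x,k}$, and therefore
\begin{equation}\label{move}
\|h\circ\rho^s_{xy}-h\|\le2\|h\circ\rho_{x,k}-h\|+\pi\|X_{y-1}h\|.
\end{equation}

\subsection{Sublinearity, analysis of the velocities}

Given a corrector $\zeta$, set $\eta=\int_0^{\pi/2}e^{-sX_0}\zeta\,ds$. For
$\varphi(p_0)\in\cC$, we have
\begin{equation}\label{grad}
\varphi(p_1)-\varphi(p_0)=X_0\int_0^{\pi/2}e^{sX_0}\varphi(p_0)\,ds,
\quad\text{hence}\quad
\xi\big(\varphi(p_1)-\varphi(p_0)\big)=\la\eta,\varphi(p_0)\ra.
\end{equation}

\begin{lemma}\label{LemSlope}
If $\zeta$ has slope $\alpha$, then
$\la\eta,\varphi(p_0)\ra=\alpha\,\partial_T\mu_T(\varphi)$ for all such $\varphi$.
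\end{lemma}

\pf
Both sides are continuous in $L^2$, so we may take $\varphi$ to be a monomial. By
shift invariance, $\xi(\tau_1\phi-\phi)=0$ for $\phi\in\cR$. Odd monomials are in
$\cR$ by \eqref{range}, and both sides vanish for them.

For distinct sites $x_1,\dots,x_k$, the polynomial
$p_0^{2k}-(2k-1)!!\prod_ip_{x_i}^2$ is homogeneous and has zero Gaussian mean. So it
has zero spherical mean, and belongs to $\cR$. Take the sites far apart and replace
them by their successors one at a time. This gives
\[
\xi\big(p_1^{2k}-p_0^{2k}\big)=(2k-1)!!\sum_{i=1}^k
\Big\la\zeta_{x_i},\ p_{x_i}p_{x_i+1}\prod_{l<i}p_{x_l+1}^2\prod_{l>i}p_{x_l}^2\Big\ra .
\]
As the distances tend to infinity, each bracket tends to $\alpha T^{k-1}$, as one
sees by approximating $\zeta$ by local functions.
\fin

\begin{lemma}\label{LemVel}
Let $\zeta$ be a corrector of slope zero. There is $w\in L^2(\mu)$ such that
$X_yw=-\zeta_y$ for all bonds of $R$, and
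\[
\|Pw\|\le Cm^{1/2},\qquad\|w\|=o(m^{3/2})\quad\text{as }m\to\infty.
\]
In particular, $\xi(\phi)=\la w,\phi\ra$ for every $\phi$ as in \eqref{range}.
\end{lemma}

\pf
Let $\phi=\sum X_yb_y$, with $b_y\in\cP$ and $y$ running over the bonds of $R$. Write
$\phi=S_Rh$ as in \eqref{range}. By \eqref{kac} and \eqref{move},
$\|h\|^2\le C_m\sum\|X_yh\|^2=-C_m\la\phi,h\ra$. Thus
$\xi(\phi)=\sum\la\zeta_y,X_yh\ra$ is bounded by a multiple of $\|\phi\|$. The Riesz
theorem provides $w$, with $\Pi w=0$, such that $\la w,X_yb\ra=\la\zeta_y,b\ra$ for
$b\in\cP$. Since $\cP$ is dense and invariant under the flow of $X_y$, it is a core,
and $X_yw=-\zeta_y$. The bound on $Pw$ is \eqref{gap}.

We now have $w\circ\rho_y-w=\tau_y\eta$. Let $\sigma$ be the shift of configurations,
so that $\tau_1f=f\circ\sigma$, and set $\mathcal T=\sigma\rho_0$. Since
$\sigma^i\rho_{0,i}=\mathcal T^i$, telescoping gives
\[
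w\circ\rho_{x,k}-w=\tau_x\sum_{i=0}^{k-1}\eta\circ\mathcal T^i .
\]
The map $\mathcal T$ preserves $\mu$ and fixes $p_0$. It acts on the other variables
as a Bernoulli shift, up to one change of sign. Its invariant functions are therefore
the functions of $p_0$, and $\eta$ is orthogonal to them by Lemma~\ref{LemSlope}. By
the mean ergodic theorem, $\|w\circ\rho_{x,k}-w\|=o(k)$, uniformly in $x$ and $m$.
Then \eqref{kac} and \eqref{move} give $\|w\|^2=o(m^3)$.
\fin

\subsection{Sublinearity, analysis of the positions}\label{SecPos}

The function $w$ says nothing about functions of the positions. We reach them through
$A$, using the velocities in $R$ as a reservoir for the angles in $\Lambda$. We regard
$\mu$ as a measure on the angles, $q_0$ being uniform.

Fix $H\ge dT/8$ and the two angles $q_{\pm(n+2)}$. Then $K=H-U$ is a function of
$q\in\T^\Lambda$. Provided it is positive, the conditional law of $q$ is proportional
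to $K^{d/2-1}dq$. We call this probability space a \emph{fibre}, and on it we set
\[
\theta=2K/d,\qquad\cG=\theta\Delta_q-\nabla U\cdot\nabla .
\]

\begin{lemma}\label{LemEll}
There is an integer $k_0\ge4$ such that, for $m=k_0n$ and $n$ large, we have
$H/2\le K\le H$ on every fibre, and
\begin{equation}\label{ell}
\|\theta\nabla\psi\|+\|\theta\nabla^2\psi\|\le C\|\cG\psi\|
\end{equation}
for all smooth $\psi$. The norms are those of the fibre, with the Hilbert-Schmidt
norm for the Hessian.
\end{lemma}

\pf
For $k_0$ large we have $U\le dT/16$, which gives the first claim and
$\theta\ge T/8$. Up to constants, we may thus use the measure
$K^{d/2}dq=e^{-\mathsf u(U)}dq$, for which $\theta^{-1}\cG$ is the reversible
diffusion generator. We have $\mathsf u'=1/\theta\le8/T$ and
$0\le\mathsf u''\le C/d$, so the Hessian of $\mathsf u(U)$ is bounded below by $-C$.
Bochner's formula gives
\[
\|\nabla^2\psi\|^2\le\|\theta^{-1}\cG\psi\|^2+C\|\nabla\psi\|^2 .
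\]
It remains to prove a Poincar\'e inequality with a uniform constant.

We use path coupling \cite{BD97}. Call block the trace on $\Lambda$ of an interval of
length $\ell$, and resample each block from its conditional law at rate one. Consider
two configurations which differ at one site. The $\ell$ blocks containing this site
remove the discrepancy. For any other block, a Taylor expansion of $\mathsf u$ shows
that both conditional laws are within $C\ell^2/d$, in total variation, of
nearest-neighbour Gibbs laws with one and the same inverse temperature, at most
$8/T$. These two Gibbs laws coincide unless the site is adjacent to the block, which
happens for at most two blocks. In that case they are Markov chains whose transition
densities are bounded below independently of $\ell$. They can then be coupled with at
most $C$ discrepancies on average.

The expected Hamming distance thus varies at a rate at most
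$-\ell+2C+C(n+\ell)\ell^3/d$. This is less than $-1$ if we choose first $\ell$ and
then $k_0$ large. Bounded functions are Lipschitz for the Hamming distance, so they
relax uniformly at rate $e^{-t}$. By reversibility the block dynamics has a spectral
gap at least $1$. On a block, the conditional density is bounded above and below, so
the conditional variance is controlled by the gradient. Summing over the blocks gives
the Poincar\'e inequality.
\fin

From now on $m=k_0n$ and $\chi=\chi_0(H/d)$, where $\chi_0$ is smooth, takes values in
$[0,1]$, vanishes on $[0,T/8]$ and equals $1$ on $[T/4,\infty)$. We write
$v^{\rm odd}$ for the odd part of $v$ under $p\mapsto-p$.

\begin{prop}\label{PropPrim}
Let $\zeta$ be a corrector of slope zero. For $n$ large, there is $v$ in the closure
of $\cP_n$ such that
\begin{align}
&\|v\|=o(n^{3/2}),\qquad\|v^{\rm odd}\|\le Cn^{1/2},\label{v1}\\
&\la v,X_yb\ra=\la\chi\zeta_y,b\ra\qquad(b\in\cP_n,\ -n\le y<n),\label{v2}\\
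&|\la v,Lf\ra|\le Ce^{-cn}\|f\|\qquad(f\in\cP_{n-2}).\label{v3}
\end{align}
\end{prop}

\pf
Let $\cR_n\subset\cP_n$ be the space of functions $Af+\sum_{y=-n}^{n-1}X_yb_y$, with
$f\in\cP_{n-1}$ and $b_y\in\cP_n$. We shall prove that
\begin{equation}\label{claim}
\chi\phi\in\cR\quad\text{and}\quad|\xi(\chi\phi)|\le o(n^{3/2})\,\|\phi\|,
\qquad\text{uniformly in }\phi\in\cR_n .
\end{equation}

\medskip

{\em First step: an elliptic problem.}
The $X_y$ above, and the part $\sum_{x\in\Lambda}(p_xD_x+F_x\partial_{p_x})$ of $A$,
preserve $\mu$, $H$ and the two frozen angles. Hence $\Pi\phi$, which is a function of
$(r,K)$, has zero mean on each fibre. Let $\psi$ be the solution with zero mean of
\[
\cG\psi=\chi\,\Pi\phi,
\]
extended by zero to $H\le dT/8$. It is invariant under a common rotation of all the
angles. The coefficients of $\theta^{-1}\cG$ are bounded with all their derivatives,
so $\psi\in\cC$ by elliptic regularity. We view $\psi$ as a function of the angles and
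of $H$, and we write $\partial_x$ for the derivative in $q_x$ at fixed $H$.

Let $\partial$ be one of $\partial_H$, $\partial_{n+2}$, $\partial_{-n-2}$. We claim
that, in $L^2(\mu)$,
\begin{equation}\label{psi}
\|\theta\nabla\psi\|+\|\theta\nabla^2\psi\|+\|\theta\nabla\partial\psi\|\le C\|\phi\| .
\end{equation}
The first two terms are bounded by integrating \eqref{ell} over the fibres. For the
third one, differentiate the equation:
\[
\cG\partial\psi=\partial(\chi\Pi\phi)-(\partial\theta)\Delta_q\psi
+\nabla\partial U\cdot\nabla\psi .
\]
We have $|\partial\theta|\le C/d$ and $|\nabla\partial U|\le C$, so the last two terms
are $O(\|\phi\|)$. As $\phi$ does not depend on the frozen angles,
$\partial\Pi\phi=(\partial K)\,\partial_K\Pi\phi$, where $|\partial K|\le C$. Let $K'$
be the kinetic energy of the $k=2n+1$ sites $|x|\le n$. On the sphere, their
velocities have a density proportional to $K^{1-d/2}(K-K')_+^{(d-k)/2-1}$. Therefore
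\[
\partial_K\Pi\phi=\Pi\Big[\phi\,\Big(\frac{(d-k)/2-1}{K-K'}-\frac{d/2-1}{K}\Big)\Big].
\]
The ratio $(K-K')/K$ has the law ${\rm Beta}((d-k)/2,k/2)$, whose inverse has a bounded
second moment. Hence $|\partial_K\Pi\phi|\le C\theta^{-1}(\Pi\phi^2)^{1/2}$, and
\eqref{psi} follows from \eqref{ell}.

\medskip

{\em Second step: a new representation of $\chi\phi$.}
Set $g=\sum_{x\in\Lambda}p_x\partial_x\psi$. By \eqref{AH}, we have
$Ag=\cG\psi+\phi_1+\phi_2$, with
\begin{align*}
\phi_1&=\sum_{x\in\Lambda}(p_x^2-\theta)\,\partial_x^2\psi,\\
\phi_2&=\sum_{x\in\Lambda}\ \sum_{|y|\le n+2,\ y\ne x}p_xp_y\,\partial_x\partial_y\psi
+\sum_{x\in\Lambda}\ \sum_{y\in R\setminus\Lambda}p_xp_y\,\tilde F_y\,\partial_x\partial_H\psi .
\end{align*}
Here $\Pi\phi_1=\Pi\phi_2=0$ and $P\phi_2=\phi_2$. On the sphere, a quadratic form with
matrix $\mathsf c$ has variance at most $C\theta^2|\mathsf c|^2$. So \eqref{psi} gives
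$\|\phi_1\|\le C\|\phi\|$ and $\|\phi_2\|\le Cn^{1/2}\|\phi\|$.

For a bond of $R$, $X_y$ only acts on the explicit factors $p_x$ in $g$. For $y=m$ and
$y=-m-1$, we have $X_yg=\pm p_yp_{y+1}\sum_xp_x\partial_x\partial_H\psi$. Thus
$\sum_y\|X_yg\|^2\le C\|\phi\|^2$. Now
\[
\chi\phi=\chi(1-\Pi)\phi-\phi_1-\phi_2+Ag,
\]
and \eqref{range} applies to the first three terms. By Lemma~\ref{LemVel},
\[
|\xi(\chi\phi)|\le C\|w\|\,\|\phi\|+\|Pw\|\,\|\phi_2\|+\gamma\|\zeta\|\sum_y\|X_yg\|
\le\big(o(n^{3/2})+Cn\big)\|\phi\| .
\]
This is \eqref{claim}.

\medskip

{\em Third step: conclusion.}
By \eqref{claim}, there is $v$ in the closure of $\cR_n$ such that
$\la v,\phi\ra=\xi(\chi\phi)$ on $\cR_n$, and $\|v\|=o(n^{3/2})$. Every odd
$\phi\in\cP_n$ belongs to $\cR_n$, by \eqref{range} applied on $[-n,n]$. For such
$\phi$, the function $\chi\phi$ is odd and is even in $p_m$, so that
$P(\chi\phi)=\chi\phi$. Hence $\la v,\phi\ra=\la Pw,\chi\phi\ra$, which completes
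\eqref{v1}. Identity \eqref{v2} follows from $\chi X_yb=X_y(\chi b)$.

Finally, $\xi(L(\chi f))=0$, so Lemma~\ref{LemCut}~(i) gives
\[
|\la v,Lf\ra|\le C\sum_y\big\|f\,c_y\,{\bf 1}_{H\le dT/4}\big\| .
\]
If $H\le dT/4$, the kinetic energy of the sites $n<|x|\le m$ is at most $dT/4$, while
its mean is at least $dT/3$. This event has probability at most $Ce^{-cn}$, and it is
independent of $f$. This proves \eqref{v3}.
\fin

\subsection{Localization}\label{SecLoc}

We wish to take $f=v$ in \eqref{v3}, after a cut-off. Conditional expectations are
not suitable, since their commutators with $A$ are unbounded. We use a cut-off which
regards a function that oscillates fast as being far away. With adjoints taken in
$L^2(\mu)$, set
\[
\cM=1+\sum_{x\in\Z}e^{|x|}\big(\partial_{p_x}^*\partial_{p_x}
+\partial_{r_x}^*\partial_{r_x}\big),\qquad Z=\log\cM .
\]
The one-site operators commute, have discrete spectrum, and vanish on constants only.
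So $Z$ has an orthonormal eigenbasis in $\cP$, made of finite products of one-site
eigenfunctions. Finitely many eigenvalues lie below any given level, and an
eigenfunction that depends on the site $x$ has eigenvalue at least $|x|-C$.

Fix $\vartheta\in C_c^\infty((-1,\frac12);[0,1])$, equal to $1$ on $[0,\frac13]$, and
set $\Theta=\vartheta(Z/n)$. For $n$ large, this is a self-adjoint operator of finite
rank, with range in $\cP_{n-2}$. It commutes with $p\mapsto-p$.

\begin{lemma}\label{LemComm}
For all $g\in L^2(\mu)$,
\[
\|[A,\Theta]g\|^2+\sum_y\|[X_y,\Theta^2]g\|^2\le Cn^{-2}\|g\|^2 .
\]
\end{lemma}

\pf
Say that a family of operators $(Y_i)$ has norm at most $C$ if
$\sum_i\|Y_ig\|^2\le C^2\|g\|^2$ for all $g$. Let $Y$ be $A$ or $X_y$. By
antisymmetry, for $f,g\in\cP$,
\[
\la f,[\cM,Y]g\ra=\sum_x\ \sum_{\partial\in\{\partial_{p_x},\partial_{r_x}\}}e^{|x|}
\Big(\la\partial f,[\partial,Y]g\ra+\la[\partial,Y]f,\partial g\ra\Big).
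\]
We have $[\partial_{p_x},A]=\partial_{r_{x-1}}-\partial_{r_x}$ and
$[\partial_{r_x},A]=V''(r_x)(\partial_{p_x}-\partial_{p_{x+1}})$, and neighbouring
weights are comparable. For $Y=A$ the right-hand side is therefore at most
$C\|\cM^{1/2}f\|\,\|\cM^{1/2}g\|$. For $Y=X_y$ it is at most
\[
C\|\cM^{1/2}f\|\ e^{|y|/2}\big(\|\partial_{p_y}g\|+\|\partial_{p_{y+1}}g\|\big).
\]
Consequently, the family of all operators
$\tilde Y=\cM^{-1/2}[\cM,Y]\cM^{-1/2}$ has finite norm.

Between eigenfunctions whose eigenvalues for $Z$ differ by $z$, the matrix elements of
$\tilde Y$ and $[Z,Y]$ are those of $Y$ multiplied by $2\sinh(z/2)$ and by $z$,
respectively. Write $z/(2\sinh(z/2))=\int k(t)e^{itz}dt$, where $k$ is a Schwartz
function. Then
\[
[Z,Y]=\int k(t)\,e^{itZ}\,\tilde Y\,e^{-itZ}\,dt,
\]
so the family of the $[Z,Y]$ has finite norm too. If
$\vartheta(z)=\int\hat\vartheta(t)e^{itz}dt$, comparing matrix elements again gives
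\[
[\Theta,Y]=\frac in\int t\,\hat\vartheta(t)\int_0^1
e^{istZ/n}\,[Z,Y]\,e^{i(1-s)tZ/n}\,ds\,dt .
\]
The same formula applies to $\vartheta^2$, and the lemma follows.
\fin

\subsection{Solving the corrector equation}

\begin{theo}\label{ThUniq}
A corrector of slope zero vanishes.
\end{theo}

\pf
Take $f=\Theta^2v$ in \eqref{v3}. Since $\la\Theta v,A\Theta v\ra=0$, we have
$\la v,Af\ra=\la v,[A,\Theta]\Theta v\ra$. The operator $[A,\Theta]\Theta$ exchanges
even and odd functions, so one of the two factors is always $v^{\rm odd}$:
\[
|\la v,Af\ra|\le Cn^{-1}\|v\|\,\|v^{\rm odd}\|=o(n).
\]
By \eqref{v2}, we have $\la v,X_y^2f\ra=\la\chi\zeta_y,X_yf\ra$ for $-n\le y<n$.
Applying \eqref{v2} to the eigenfunctions in the range of $\Theta$, we also get
$X_yf=[X_y,\Theta^2]v-\Theta^2(\chi\zeta_y)$. By Lemma~\ref{LemComm},
\[
\gamma\sum_{-n\le y<n}\|\Theta(\chi\zeta_y)\|^2
\le|\la v,Af\ra|+Cn^{-1/2}\|\zeta\|\,\|v\|+Ce^{-cn}\|v\|=o(n).
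\]
On the other hand, $\|\Theta(\chi\zeta_y)\|\to\|\zeta\|$ uniformly in $|y|\le n/4$.
Indeed, $\mu(\chi\ne1)\to0$, and $\zeta$ can be approximated by a finite sum of
eigenfunctions, whose translates by $y$ have eigenvalues at most $|y|+C\le n/3$. Hence
$\zeta=0$.
\fin

\begin{theo}\label{ThGK}
The limit \eqref{GK} exists, and every corrector at temperature $T$ satisfies
\begin{equation}\label{law}
\xi(j_0)=-(\kappa(T)-\gamma)\ \xi(p_1^2-p_0^2).
\end{equation}
The function $\kappa$ is continuous on $(0,\infty)$, and
\[
0\le\kappa(T)-\gamma\le\frac{\mu_T(V'^2)}{\gamma T}=\frac{\mu_T(V'')}{\gamma}.
\]
If $V$ is not constant, then $\kappa(T)>\gamma$ for all $T$.
\end{theo}

\pf
On the ring, let $v_\lambda=-T^{-2}(\lambda-L^*)^{-1}J$. This function is shift
invariant. The quantity under the limit in \eqref{GK} is
$k_{\lambda,N}=-\la v_\lambda,j_0\ra=\la X_0v_\lambda,a_0\ra$, and the energy identity
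reads
\[
\lambda N^{-1}\|v_\lambda\|^2+\gamma\|X_0v_\lambda\|^2=T^{-2}k_{\lambda,N}.
\]
Hence $0\le k_{\lambda,N}\le\|a_0\|^2/(\gamma T^2)$, which is the announced bound, and
the left-hand side is bounded.

Set $\zeta=T^{-2}p_0p_1-X_0v_\lambda$. Then $\la\zeta,p_0p_1\ra=1$ and
$\la\zeta,a_0\ra=-k_{\lambda,N}$. Suppose that $Lf=\sum X_yb_y$, and let
$v_0=T^{-2}\sum_xx\,e_x$, summed over a large fixed interval. For the relevant $y$ we
have $\zeta_y=-X_y(v_0+v_\lambda)$. Moreover $\la v_0,Lf\ra=-T^{-2}\la J,f\ra$, because
the current of the noise telescopes. Therefore
\[
\sum_y\la\zeta_y,b_y\ra=\la v_0+v_\lambda,Lf\ra=\lambda\la v_\lambda,f\ra
=\lambda\Big\la v_\lambda,\frac1N\sum_x\tau_x\big(f-\mu(f)\big)\Big\ra=O(\sqrt\lambda).
\]
Every weak limit point, as $\lambda\to0$ and $N\to\infty$, is thus a corrector of slope
one. By Theorem~\ref{ThUniq} there is only one such corrector, and all the others are
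its multiples. This gives the convergence and \eqref{law}.

Condition \eqref{corr} says that the form $b\mapsto\mu_T(\zeta b)$ vanishes on a
subspace of $\cC$ which does not depend on $T$. If $T_k\to T$, the correctors of slope
one have bounded norms. Every limit point of the associated forms then comes from a
corrector of slope one at temperature $T$. So $\kappa$ is continuous.

Suppose finally that $\kappa(T)=\gamma$. The energy identity shows that $p_0p_1$ is a
corrector. By the computation above, $\sum_x\la j_x,f\ra=0$ whenever
$Lf=\sum X_yb_y$. With vectors indexed by the sites $1,2,3$, take
$f=p\cdot(F\times Dg)$, where $g$ is a smooth local function of $r$. The field
$F\times Dg$ is divergence free and orthogonal to $F$, so $\Pi Af=0$ and $f$ is
admissible. Integrating by parts,
\[
\sum_x\la j_x,f\ra=-T\,\mu\big(g\,[F_1V''(r_2)+F_3V''(r_1)]\big).
\]
The bracket must vanish identically. Its only term depending on $r_3$ is
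$V'(r_3)V''(r_1)$, so $V$ is constant.
\fin

\section{Convergence}\label{SecCV}

We return to the open chain \eqref{gen}. For a law with density $f$, define
\[
s_x=-NX_x\log f,\qquad I_x=N^{-2}\,\E\,s_x^2,\qquad
I_-=\E\big(\partial_{p_1}\log f+p_1/T_-\big)^2,
\]
and $I_+$ in the same way. Set $\cI=\sum_xI_x+I_-+I_+$. Integration by parts gives
\begin{equation}\label{ibp}
N\,\E[X_xb]=\E[s_xb],\qquad
\big|\E[\partial_{p_1}g-p_1g/T_-]\big|\le(I_-\,\E g^2)^{1/2}.
\end{equation}
In particular $|\E j_x|\le C(I_x\,\E p_x^2)^{1/2}$ and $\E p_1^2\le C(1+I_-)$. We fix
$t_\star>0$ and work under the following assumption, which will also be checked for
the stationary state.

\begin{hyp}\label{Hyp}
Under the laws $\nu_t^N$, we have
\[
\sup_{t\le t_\star}\E\,\hh\le C,\qquad\int_0^{t_\star}\cI\,dt\le C/N .
\]
\end{hyp}

\subsection{A priori estimates}

\begin{lemma}\label{LemEnt}
If the relative entropy $\Ent(\nu_0^N|\mu_1)$ is $O(N)$, then Hypothesis~\ref{Hyp}
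holds.
\end{lemma}

\pf
Let $\beta_x$ be affine, with $\beta_1=1/T_-$ and $\beta_N=1/T_+$, and let $\mu^*$ be
proportional to $\exp(-\sum\beta_xe_x)$. The usual computation of the entropy
production gives
\begin{equation}\label{ent}
\frac1{N^2}\frac d{dt}\Ent(\nu^N_t|\mu^*)+c\,\cI\le
\frac{\beta_N-\beta_1}{N-1}\sum_{x=1}^{N-1}\E\big[j_x-\gamma(p_{x+1}^2-p_x^2)\big].
\end{equation}
The computation is legitimate for Schwartz densities, which the dynamics preserves.
The integrated form of \eqref{ent} extends to general data by approximation and lower
semicontinuity.

The entropy inequality gives $N\E\,\hh\le C(\Ent+N)$, for either reference measure. In
particular the initial entropy with respect to $\mu^*$ is $O(N)$. By \eqref{ibp}, the
right-hand side of \eqref{ent} is at most $\frac c2\cI+CN^{-2}(\Ent+N)$. We conclude by
the Gronwall lemma.
\fin

Entropy does not make the energies uniformly integrable. We obtain this from a
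corrected $H^{-1}$ norm, which will also provide stability. Let $\mathsf K$ be the
symmetric matrix of the quadratic form
\[
\sum_{x=1}^{N-1}(z_{x+1}-z_x)^2+\frac{\tilde\gamma}\gamma\,(z_1^2+z_N^2),
\]
and let $\mathsf G=\mathsf K^{-1}$. Then $N^{-1}\mathsf G$ converges uniformly to the
Dirichlet Green function of $[0,1]$. With $j_0=j_N=0$ we have
\[
L_Ne_x=j_{x-1}-j_x-\gamma\big(\mathsf K(p^2-\ell)\big)_x,
\]
where $\ell_x$ is affine and converges to $\ell(u)=(1-u)T_-+uT_+$.

Given $\hat e\in C^1([0,t_\star]\times[0,1])$, put $\hat e_x=\hat e(t,x/N)$ and define
\begin{align*}
&\varphi=N^{-2}\mathsf G(e-\hat e),\qquad\omega_x=N(\varphi_{x+1}-\varphi_x),\qquad
M=1+\frac1N\sum_xp_x^4,\\
&Q_0=\frac1{2N}\,\varphi\cdot(e-\hat e),\qquad
\Gamma=\frac1{24}\sum_{x=2}^{N-1}p_x^4,\qquad Q=Q_0-N^{-3}\Gamma .
\end{align*}
Below, constants may depend on $\hat e$. The entries of $\mathsf G$ are nonnegative,
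and $\mathsf G_{xx}\ge1/2$ for $1<x<N$. Hence
$\Gamma\le\frac23\cdot\frac12\,e\cdot\mathsf Ge$, and
\begin{equation}\label{Qb}
cQ_0-C\le Q\le Q_0\le C(1+\hh)^2,\qquad Q_0-Q\le C\hh^2/N .
\end{equation}
We also have $\frac1N\sum\omega_x^2\le2Q_0$ and
$\omega_x-\omega_{x-1}=-(e_x-\hat e_x)/N$. It follows that
$\max\omega_x^2\le C(1+Q_0)M^{1/2}$, and so
\begin{equation}\label{om}
\frac1N\sum_x\omega_x^6\le C(1+Q_0)^3M .
\end{equation}

\begin{lemma}\label{LemQ}
We have
\begin{equation}\label{dQ}
\frac d{dt}\E\big[-e^{-Q}\big]\le\E\Big[e^{-Q}\Big(\frac1N\sum_x
\big(s_xa_x\omega_x-\gamma W_x+O_x-\varphi_x\partial_t\hat e_x\big)+\mathcal E\Big)\Big].
\end{equation}
Here $W_x=(e_x-\hat e_x)(p_x^2-\ell_x)-c_xp_x^4$, where $c_x\le23/48$ for all $x$ and
$c_x=1/3$ for $3\le x\le N-2$. The term $O_x$ is local, odd and cubic in $p$, and
\[
\mathcal E=CN^{-2}\sum_x\omega_x^2p_x^2+C(M/N)^{1/2}.
\]
Under Hypothesis~\ref{Hyp}, for every $k$,
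\begin{equation}\label{four}
\int_0^{t_\star}\E\big[e^{-Q}M\big]dt\le C,\qquad
\int_0^{t_\star}\E\big[M\,{\bf 1}_{\hh\le k}\big]dt\le C_k .
\end{equation}
\end{lemma}

\pf
Let $\varrho\le1$ be the value of the quadratic form of $\mathsf G$ on the difference
of two consecutive basis vectors. It is an effective resistance, equal to $1-O(1/N)$
and independent of the bond. We have $X_x\omega_x=-\varrho\,p_xp_{x+1}/N$, and
\[
N^2L_NQ_0\le\sum_x\omega_xj_x-\frac\gamma N\sum_x(e_x-\hat e_x)(p_x^2-\ell_x)
+\frac\gamma N\sum_xp_x^2p_{x+1}^2+\frac CN(p_1^2+p_N^2).
\]
Since $X_x^2p_x^4=12p_x^2p_{x+1}^2-4p_x^4$, we get
\[
\sum_xp_x^2p_{x+1}^2-S\Gamma=\frac13\sum_{x=2}^{N-1}p_x^4
+\frac12\big(p_1^2p_2^2+p_{N-1}^2p_N^2\big).
\]
We bound $\frac12p_1^2p_2^2$ by $\frac37p_1^4+\frac7{48}p_2^4$, and likewise at the
other end. The baths do not act on $\Gamma$. Thus
\begin{equation}\label{LQ}
N^2L_NQ\le\sum_x\omega_xj_x-\frac\gamma N\sum_xW_x-\frac1NA\Gamma+C(M/N)^{1/2}.
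\end{equation}
Next, $L_N(-e^{-Q})\le e^{-Q}\big(L_NQ-\gamma\sum(X_xQ)^2\big)$. By \eqref{cur} and
\eqref{ibp},
\[
\E\big[e^{-Q}\omega_xj_x\big]=\E\Big[e^{-Q}\Big(\frac1Ns_xa_x\omega_x
+\frac\varrho Na_xp_xp_{x+1}+a_x\omega_xX_xQ\Big)\Big].
\]
The last term is at most $\gamma N^2(X_xQ)^2+CN^{-2}\omega_x^2p_x^2$. This proves
\eqref{dQ}, with $O_x=\varrho\,a_xp_xp_{x+1}-\frac16p_x^3F_x{\bf 1}_{1<x<N}$.

Let $Y$ be the first integral in \eqref{four}, which is finite by \eqref{Qb}. We have
$W_x\ge cp_x^4-C$ and $|\varphi_x|\le CM^{1/2}$. Apply H\"older's inequality, with the
exponents $2$, $4$, $6$ for $s_x$, $a_x$, $\omega_x$. Using \eqref{Qb}, \eqref{om} and
Hypothesis~\ref{Hyp}, we obtain from \eqref{dQ} that
$cY\le C(1+Y^{5/12}+Y^{3/4}+Y^{5/6})$. So $Y$ is bounded. The second bound follows by
\eqref{Qb}.
\fin

\subsection{Identifying the corrector}

Choose $t$ uniformly in $[0,t_\star]$, a configuration with law $\nu^N_t$, and a site
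$x$ uniformly. Let $\PP_N$ be the joint law of
\[
t,\qquad u=x/N,\qquad\pi^N,\qquad{\bf z}=(p_{x+y},r_{x+y})_{y\in\Z},\qquad
(s_{x+y})_{y\in\Z},
\]
undefined entries being set to zero. By Hypothesis~\ref{Hyp} these laws are tight. We
extract a subsequence converging to a law $\PP$, and we write $\E_N$, $\E_\infty$ for
the expectations. In the limit the variables are labelled relative to $x$. We have
$\E_\infty s_0^2<\infty$. Given $(t,u,\pi)$, the law of $({\bf z},s)$ is shift
invariant.

\begin{prop}\label{PropLoc}
Almost surely, $\pi=\en(T(u))\,du$ for a positive function $T\in H^1(0,1)$ with
$T(0)=T_-$ and $T(1)=T_+$. Given $(t,u,\pi)$, the law of ${\bf z}$ is $\mu_{T(u)}$, and
\begin{equation}\label{flux}
\E_\infty[s_0a_0\,|\,t,u,\pi]=-\big(\kappa(T(u))-\gamma\big)\,T'(u).
\end{equation}
\end{prop}

\pf

{\em First step: two identities.}
Let $\Psi=G(t,u)\,\psi$, where $\psi=\psi(\pi(1),\pi(G_1),\dots,\pi(G_k))$. The
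functions $G$, $\psi$, $G_i$ are smooth, and compactly supported in
$(0,t_\star)\times(0,1)$, $\R^{k+1}$, $(0,1)$ respectively. We claim that
\begin{align}
N\,\E_N[\Psi\,X_yb]&\to\E_\infty[\Psi s_yb]&&(b\in\cC\text{ of at most linear growth}),
\label{id1}\\
N\,\E_N[\Psi\,Lf]&\to0&&(f\in\cC_0).\label{id2}
\end{align}
On the support of $\psi$, $\hh$ is bounded, so \eqref{four} is available. We have
$X_y\psi=-\alpha_yp_yp_{y+1}$ and $A\psi=\sum_y\alpha_yj_y$, where
\[
\alpha_y=\frac1N\sum_i\partial_i\psi\,\Big(G_i\big(\tfrac{y+1}N\big)
-G_i\big(\tfrac yN\big)\Big)=O(N^{-2}).
\]
So \eqref{id1} follows from \eqref{ibp}, the product $\Psi s_yb$ being bounded in
$L^{4/3}$.

For \eqref{id2}, set $\bar f=\frac1N\sum_xG(t,x/N)\tau_xf$. This function is bounded,
it does not depend on $p_1$ or $p_N$, and $X_y\bar f=O((1+|p_y|+|p_{y+1}|)/N)$. The
time integral of $\E(\partial_t+N^2L_N)(\psi\bar f)$ vanishes. It is therefore enough
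to show that
\[
N\int_0^{t_\star}\E\Big[\bar fL_N\psi+2\gamma\sum_yX_y\psi\,X_y\bar f\Big]dt\to0 .
\]
Leaving the baths aside, the bracket equals
$\sum_yX_y\big(\bar f\alpha_y(a_y-\gamma p_yp_{y+1})\big)+O(N^{-2}M)$. By \eqref{ibp} and
\eqref{four}, it contributes $O(1/N)$. For the left bath, apply \eqref{ibp} with
$g=\bar f\partial_{p_1}\psi=O(|p_1|/N)$. Its contribution is at most
$C\int(I_-(1+I_-))^{1/2}dt\to0$. The right bath is treated in the same way.

\medskip

{\em Second step: local equilibrium.}
Let $\nu$ be the conditional law of ${\bf z}$ given $(t,u,\pi)$. Dividing \eqref{id1}
and \eqref{id2} by $N$, we find $\nu(X_yf)=\nu(Af)=0$ for $f\in\cC_0$. By truncation
this extends to local $f$ that are bounded together with their first derivatives. So
$\nu$ is invariant under rotations of finitely many velocities. By Freedman's theorem
\cite[Chapter~1]{Kal05}, there is a random variable $\mathsf T\ge0$ such that, given
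$(r,\mathsf T)$, the velocities are independent centred Gaussians of variance
$\mathsf T$.

We check that $\mathsf T>0$. Let $g_\ep(p)=\log\frac{1+p^2}{\ep+p^2}$, with $0<\ep<1$.
Then $|g_\ep(p_{x+1})-g_\ep(p_x)|\le2\big|\log|p_{x+1}/p_x|\big|$. This difference has
zero mean on circles, so it equals $X_xb$ with $|b|\le C$, uniformly in $\ep$. Hence
\[
\E\,g_\ep(p_x)\le\E\,g_\ep(p_1)+C(N\cI)^{1/2}.
\]
Every bounded smooth function with zero mean under $\mu_{T_-}$ has the form
$g'-pg/T_-$, with $g$ bounded. By \eqref{ibp}, the time average of $\E\,g_\ep(p_1)$
tends to $\mu_{T_-}(g_\ep)\le C$. Letting $\ep\to0$ gives $\PP(p_0=0)=0$.

We now argue as in \cite{FFL94}. Set $A_k=\frac1k\sum_{y=1}^k\cos p_y$, which tends to
$e^{-\mathsf T/2}$. Take $f=\sin(p_0)\,g(r)\,\chi(A_k)$, with $g$ local and $g,\chi$
smooth. The terms of $Af$ which are odd in some velocity have zero mean. The others
give
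\[
\nu\big[e^{-\mathsf T/2}\chi(A_k)\,(\mathsf TD_0g+F_0g)\big]=0 .
\]
Letting $k\to\infty$, we obtain $\nu[\mathsf TD_xg+F_xg\,|\,\mathsf T]=0$ for all $x$.
So, given $\mathsf T$ and the other $r_y$, a block of consecutive variables $r_y$ is
distributed according to $\mu_{\mathsf T}$, conditioned on its sum in $\T$. The
convolution powers of a positive density on $\T$ converge uniformly to the constant
density. Letting the block grow, we see that the law of ${\bf z}$ given $\mathsf T$ is
$\mu_{\mathsf T}$.

\medskip

{\em Third step: the temperature is a function of $(u,\pi)$.}
By \eqref{grad} and \eqref{ibp}, which apply to any bounded observable, the quarter
turn $\rho_y$ changes the expectation of $\cos p_z\cos p_{z'}$ by at most
$CI_y^{1/2}$. When $z\ne z'$ vary in an interval, this expectation therefore varies by
at most $C\sum I_y^{1/2}$, the sum running over the interval. Expanding the square, we
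deduce that
\[
\limsup_N\ \sup_{k\le y\le\ep N}\E_N(A_k-\tau_yA_k)^2\le C(\ep+1/k).
\]
Let $E_k=\frac1k\sum_{y=1}^ke_y$. By the second step, $A_k-e^{-\mathsf T/2}$ and
$E_k-\en(\mathsf T)$ tend to zero in probability under $\PP$, and $\en(\mathsf T)$ is a
continuous function of $e^{-\mathsf T/2}$. So $E_k-\tau_yE_k$ tends to zero in
probability, uniformly in $k\le y\le\ep N$, as $N\to\infty$, then $\ep\to0$, then
$k\to\infty$.

By \eqref{four}, the $E_k$ are bounded in $L^2$ on the events where $\hh$ is bounded,
and $\pi$ has a density in $L^2(0,1)$. Averaging over $y$, we find that
$E_k-\ep^{-1}\pi([u,u+\ep])$ tends to zero in the same sense. Thus $\en(\mathsf T)$ is
the density of $\pi$ at $u$. We write $\mathsf T=T(u)$.

\medskip

{\em Fourth step: the corrector.}
Set $\zeta=\E_\infty[s_0\,|\,t,u,\pi,{\bf z}]$. For almost every $(t,u,\pi)$ this is an
element of $L^2(\mu_{T(u)})$, and its translates are the conditional expectations of
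the $s_y$. Let $Lf=\sum X_yb_y$ be a relation as in Lemma~\ref{LemCut}~(ii). By
\eqref{id1} and \eqref{id2}, $\la\zeta,\sum\tau_{-y}b_y\ra=0$ almost surely. The set of
these functions $\sum\tau_{-y}b_y$ has a countable subset which is dense in it for all
the norms $L^2(\mu_T)$. Hence $\zeta$ is almost surely a corrector. Call its slope
$\alpha(u)$.

By \eqref{grad}, we have $\cos p_1-\cos p_0=X_0b$ with $b$ bounded. For this $b$,
\eqref{id1} remains true when $G$ does not vanish at $u=0,1$. We sum by parts on its
left-hand side. By \eqref{ibp}, the boundary terms $\cos p_1$ and $\cos p_N$ may be
replaced by $e^{-T_-/2}$ and $e^{-T_+/2}$, as in the second step. Lemma~\ref{LemSlope}
evaluates the right-hand side. We obtain, almost surely and for all
$G\in C^1([0,1])$,
\[
G(1)e^{-T_+/2}-G(0)e^{-T_-/2}-\int_0^1G'e^{-T/2}\,du=-\frac12\int_0^1G\,\alpha\,e^{-T/2}\,du .
\]
Now $|\alpha|\le T\|\zeta\|$, and $\|\zeta\|$ is in $L^2(du)$. So $e^{-T/2}$ is in
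$H^1$ and takes the expected boundary values. Wherever $T$ is finite we have
$T'=\alpha$, hence $|T'|\le T\|\zeta\|$. By the Gronwall lemma, $T$ stays in a compact
subset of $(0,\infty)$. Finally, \eqref{flux} is \eqref{law}.
\fin

\subsection{Stability}

Let $T_0$ be a measurable function from $[0,1]$ to a compact subset of $(0,\infty)$.
On such sets, $\Phi\circ\en^{-1}$ is increasing and bi-Lipschitz. By the classical
theory of the filtration equation \cite[Chapter~5]{Vaz07}, problem \eqref{heat} has a
unique weak solution $\bar T$ with initial value $T_0$, with values in a compact subset
of $(0,\infty)$, and such that $\Phi(\bar T)\in L^2(0,t_\star;H^1)$. It is continuous
in time with values in $L^2$. Put $\bar e=\en(\bar T)$ and $\bar\Phi=\Phi(\bar T)$.

Let $P_k$ be the projector on the first $k$ sine modes, and $\Phi_0$ the affine
function of $u$ with boundary values $\Phi(T_\pm)$. We take
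\[
\hat e=P_k\bar e,\qquad\hat\Phi=\Phi_0+P_k(\bar\Phi-\Phi_0),\qquad
\ep_k=|\hat e-\bar e|^2+|\hat\Phi-\bar\Phi|^2 .
\]
Then $\partial_t\hat e=\partial_u^2\hat\Phi$, and $\ep_k\to0$ in $L^1(dt\,du)$. We write
$\|\cdot\|_{-1}$ for the dual norm of $H^1_0(0,1)$.

\begin{prop}\label{PropStab}
Under Hypothesis~\ref{Hyp}, along the subsequence defining $\PP$,
\[
\limsup_N\Big[\E\big(-e^{-Q}\big)\Big]_{t=0}^{t=t_\star}\le
t_\star\,\E_\infty\Big[-c\,e^{-\frac12\|\pi-\hat e\|_{-1}^2}\,|\en(T)-\bar e|^2+C\ep_k\Big],
\]
where $c$ and $C$ do not depend on $k$.
\end{prop}

\pf
We pass to the limit in \eqref{dQ}. Let $\varphi$ now denote the solution of
$-\varphi''=\en(T)-\hat e$ that vanishes at $0$ and $1$. Jointly with the other
variables, $\varphi_x$, $\omega_x$ and $Q$ converge in law to $\varphi(u)$,
$\varphi'(u)$ and $\frac12\|\pi-\hat e\|_{-1}^2$. By \eqref{om} and \eqref{four}, the
terms containing $s_x$, $O_x$ and $\varphi_x$ are uniformly integrable, and
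$\mathcal E$ does not contribute. The term $O_x$ has zero mean under $\mu_T$. The term
$W_x$ is bounded below, so Fatou's lemma applies to it. Since
${\rm Cov}(e_0,p_0^2)=T^2=\frac13\mu_T(p_0^4)$, its mean under $\mu_T$ is
$(\en(T)-\hat e)(T-\ell)$.

By \eqref{flux}, for fixed $(t,\pi)$, the factor of $e^{-Q}$ in the limit is
\begin{align*}
&\int_0^1\Big(-\varphi'\,(\kappa(T)-\gamma)T'+\gamma\varphi''\,(T-\ell)
-\varphi\,\partial_u^2\hat\Phi\Big)du\\
&\qquad=-\int_0^1\varphi'\,\big(\Phi(T)-\hat\Phi\big)'\,du
=-\int_0^1\big(\en(T)-\hat e\big)\big(\Phi(T)-\hat\Phi\big)\,du .
\end{align*}
We have used that $\varphi$, $T-\ell$ and $\Phi(T)-\hat\Phi$ vanish at both ends.
Recall that $\kappa$ is bounded above and below, that $\en(T)-T/2$ is bounded, and that
$\bar T$ stays in a compact set. So $\Phi(T)-\bar\Phi$ and $\en(T)-\bar e$ have the same
sign and comparable sizes, uniformly in $T>0$. By Young's inequality, the last
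integrand, with its sign, is at most $-c|\en(T)-\bar e|^2+C\ep_k$.
\fin

\begin{theo}\label{ThHeat}
Let $V\in C^\infty(\T)$ be nonnegative, and let $\gamma,\tilde\gamma,T_\pm>0$. Let $T_0$
and $\bar T$ be as above. Assume that $\Ent(\nu_0^N|\mu_1)=O(N)$, and that, for every
continuous $G$ vanishing at $0$ and $1$,
\begin{equation}\label{cv}
\frac1N\sum_{x=1}^NG(x/N)\,e_x\ \longrightarrow\ \int_0^1G(u)\,\en(\bar T(t,u))\,du
\quad\text{in probability under }\nu^N_t
\end{equation}
holds at $t=0$. Then \eqref{cv} holds for every $t\ge0$.
\end{theo}

\pf
Fix $t_\star$. Hypothesis~\ref{Hyp} holds by Lemma~\ref{LemEnt}, and $\hh$ is tight at
each time. By \eqref{Qb} and the convergence of the Green function,
$Q-\frac12\|\pi^N-\hat e\|_{-1}^2$ tends to zero in probability at each time. At $t=0$,
the assumption gives $Q\to\frac12\|\bar e(0)-\hat e(0)\|^2_{-1}$.
Proposition~\ref{PropStab} applies to any subsequence, after a further extraction.
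Hence, under $\nu^N_{t_\star}$,
\[
\lim_{k\to\infty}\limsup_{N\to\infty}\
\E\Big[1-e^{-\frac12\|\pi^N-P_k\bar e(t_\star)\|_{-1}^2}\Big]=0 .
\]
So $\pi^N$ tends to $\bar e(t_\star)$ in $H^{-1}$, in probability. As $\hh$ is tight,
\eqref{cv} follows.
\fin

\section{The stationary case}\label{SecStat}

\subsection{The stationary state}

We assume that $T_->T_+$. The opposite case follows by reflection, and for $T_-=T_+$
the stationary state is $\mu_{T_-}$.

\begin{lemma}\label{LemStat}
For $N$ large, the chain has a unique stationary law $\nu^N$. It satisfies
Hypothesis~\ref{Hyp}, and its current
$J_N=\E[j_x-\gamma(p_{x+1}^2-p_x^2)]$ satisfies $0\le J_N\le C/N$.
\end{lemma}

\pf
Take $\hat e=0$ and fix $N$. By \eqref{LQ}, $L_NQ$ is at most a negative multiple of
$\sum p_x^4$ plus a constant. So the time averages of $\nu_t^N$, starting from $\mu^*$,
have bounded fourth moments, and their limit points are stationary. The brackets of
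$\partial_{p_1}$ with the $X_x$ give all the $\partial_{p_x}$, and one more bracket with
$A$ gives the $D_x$. By H\"ormander's theorem the process is strong Feller. The noise
can steer the velocities close to any path, and with them the angles, so the process is
irreducible by the support theorem. This proves uniqueness.

Set $m_x=\E p_x^2$. By stationarity, $J_N$ does not depend on $x$, and
\begin{equation}\label{bd}
J_N=\tilde\gamma(T_--m_1)=\tilde\gamma(m_N-T_+).
\end{equation}
Average \eqref{ent} in time. Since $\cI$ is convex and lower semicontinuous, we get
$\cI\le CJ_N$. In particular $J_N\ge0$ and $m_1\le T_-$. If $J_N>0$, then
\[
\gamma(m_{x+1}-m_x)\le C(I_xm_x)^{1/2}-J_N\le C'm_xI_x/J_N,
\]
and so $m_x\le m_1\exp(C\cI/J_N)\le C$ for all $x$. If $J_N=0$, then $\cI=0$ and $m_x$
is constant. Summing the definition of $J_N$ over the bonds now gives
$(N-1)J_N\le\gamma T_-+C(NJ_N)^{1/2}$. Hence $J_N$ and $\cI$ are $O(1/N)$.
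\fin

\subsection{Conclusion in the stationary case}

\begin{theo}\label{ThFourier}
Let $V\in C^\infty(\T)$ be nonnegative, and let $\gamma,\tilde\gamma,T_\pm>0$. Define
$\bar T$ by the second formula in \eqref{fourier}. Under the stationary law, \eqref{cv}
holds with this profile, and
\[
\lim_{N\to\infty}NJ_N=\int_{T_+}^{T_-}\kappa(T)\,dT .
\]
\end{theo}

\pf

{\em First step: the profile.}
The function $\bar T$ is a stationary solution of \eqref{heat}. The left-hand side in
Proposition~\ref{PropStab} vanishes. Letting $k\to\infty$, we find that $T=\bar T$
almost surely, for every limit law $\PP$. This gives \eqref{cv}.

\medskip

{\em Second step: the current.}
It remains to show that rare configurations of large energy carry no current. Set
$\bar J=-\kappa(\bar T)\bar T'=\Phi(T_-)-\Phi(T_+)$. We have
\begin{equation}\label{bal}
NJ_N=\E[s_xa_x]-\gamma N(m_{x+1}-m_x).
\end{equation}
As a function of $u=x/N$, $\E[s_xa_x]$ is bounded in $L^2(0,1)$, and $\E s_x^2$ is
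bounded in $L^1(0,1)$. By \eqref{bal}, the interpolation of $m_x$ is bounded in $H^1$.
Along a subsequence we may therefore assume that $NJ_N\to J_*$, and that
\[
m_x\to\bar T+\delta\ \text{ uniformly},\qquad
\E[s_xa_x]\rightharpoonup-(\kappa(\bar T)-\gamma)\bar T'+i,\qquad
\E s_x^2\,du\rightharpoonup\mathfrak m .
\]
Here $\mathfrak m$ is a finite measure, $i\in L^2$ and $\delta\in H^1$. We have
$\delta\ge0$ by Fatou's lemma, and $\delta(0)=\delta(1)=0$ by \eqref{bd}.

Split $a_x$ into a bounded part and a part supported in $|p_x|\ge k$. The limit of the
first part is computed by $\PP$, and it tends to \eqref{flux} as $k\to\infty$. Apply the
Cauchy-Schwarz inequality to the second part, using $|a_x|\le C|p_x|$. For every closed
interval $I$ we obtain
\[
\Big|\int_Ii\,du\Big|^2\le C\,\mathfrak m(I)\int_I\delta\,du .
\]
By Lebesgue differentiation, $|i|\le C(\mathfrak m'\delta)^{1/2}$ almost everywhere,
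where $\mathfrak m'\in L^1$ is the density of the absolutely continuous part of
$\mathfrak m$. The limit of \eqref{bal} is
\[
\gamma\,\delta'=i-(J_*-\bar J).
\]
If $J_*>\bar J$, Young's inequality gives
$\gamma\delta'\le C\mathfrak m'\delta/(J_*-\bar J)$. As $\delta(0)=0$, the Gronwall lemma
yields $\delta=0$. Then $i=0$ and $J_*=\bar J$, a contradiction. If $J_*<\bar J$, the
same argument applies starting from $u=1$. Hence $J_*=\bar J$.
\fin

\end{document}
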